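\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem*{mainthm}{Main Theorem}
\def\mc{\mathbb C}\def\md{\mathbb D}\def\cR{\mathcal R}\def\cT{\mathcal T}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}
\title{Poly-time computability of quadratic Julia sets\\ at almost every complex parameter.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a quadratic Julia set is poly-time computable if the multipliers of all cycles lie outside a disk of radius greater than one, and that almost every non-hyperbolic parameter has this property. Hence the Julia set of $z^2+c$ is poly-time for almost every $c\in\mc$.
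\end{abstract}

\section{Introduction.}

A picture of a Julia set is made by following the orbit of each pixel until its fate becomes clear. For an expanding map, the number of steps is proportional to the number of digits of resolution. Without expansion it can be exponentially larger, and then a fast algorithm has to jump over long stretches of the orbit. It is natural to ask whether this can be done for a typical map.

Let $J_c$ be the Julia set of $f_c(z)=z^2+c$. Dudko and Yampolsky \cite[Question 2]{DY2} posed the following problem.

\medskip\noindent
{\bf Question.} {\sl Do the parameters $c\in\mc$ for which $J_c$ cannot be computed in polynomial time form a set of zero area?}

\medskip\noindent
Such parameters exist. There are non-computable quadratic Julia sets \cite{BY}, and computable ones of arbitrarily high complexity \cite{BBY}, even with $c$ real \cite{RY2}. In the positive direction, polynomial time bounds are known for hyperbolic maps \cite{Br1,Re}, parabolic maps \cite{Br2}, maps with non-recurrent critical orbits \cite{D}, and the Feigenbaum map \cite{DY1}. In \cite{DY2} such a bound was proved for Collet-Eckmann maps. Combined with a theorem of Avila and Moreira \cite{AM}, it covers almost every {\it real} $c$.

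To reach almost every complex $c$ in the same way, one would need to know that almost every quadratic polynomial is hyperbolic or Collet-Eckmann. That conjecture is stronger than density of hyperbolicity (see the discussion in \cite{RY1}), and to our knowledge the Question has remained open. We answer it unconditionally.

\begin{mainthm}
The set of $c\in\mc$ for which $J_c$ is not poly-time has zero area.
\end{mainthm}

We do not show that non-hyperbolic parameters are rare. Instead we give an algorithm that works under a much weaker condition than that of Collet and Eckmann, and prove that this condition is typical. Neither step uses renormalization or a priori bounds.

\subsection{Preliminaries on computability}
We use the model of \cite{BY,DY2}. A Turing machine has access to $c$ through an oracle, which supplies a dyadic $2^{-m}$-approximation of $c$ at the cost of $m$ units of time.

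\begin{Def}\label{DefPoly}
The set $J_c$ is poly-time if some such machine, given $n$ and a point $z\in2^{-n-2}(\mathbb Z+i\mathbb Z)$, halts in time polynomial in $n$, returning $1$ if $\dist(z,J_c)\le2^{-n-2}$ and $0$ if $\dist(z,J_c)\ge2^{-n-1}$.
\end{Def}

As in \cite{DY2}, the machine may use a finite amount of non-uniform information about $c$. Ours needs one integer.

\subsection{Uniformly repelling maps and the statement of the principal results}

\begin{Def}
We call $f_c$ uniformly repelling if there is $\eta>0$ such that the multiplier $\lambda$ of every cycle of $f_c$ in $\mc$ satisfies $|\lambda|\ge1+\eta$.
\end{Def}

The bound is not required to grow with the period. By contrast, the Exponential Shrinking of Components condition used in \cite{DY2}, which Collet-Eckmann maps satisfy, forces the multipliers of repelling cycles to grow exponentially with the period \cite{PRS}.

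\begin{Th}\label{ThPar}
For almost every $c\in\mc$, the map $f_c$ is hyperbolic or uniformly repelling.
\end{Th}

\begin{Th}\label{ThAlg}
If $f_c$ is uniformly repelling, then $J_c$ is poly-time.
\end{Th}

These two theorems and the hyperbolic case \cite{Br1,Re} give the Main Theorem. Theorem~\ref{ThAlg} also contains the non-hyperbolic quadratic case of the principal result of \cite{DY2}, so the statement for almost every real $c$ is recovered as well. We do not treat maps of higher degree, and we make no attempt to optimize the running time.

Several ideas come from earlier work. The proof of Theorem~\ref{ThPar} starts from Levin's formula for the derivative of a multiplier \cite{Le}, and from the contraction of quadratic differentials under push-forward, used as in \cite{Ep,Le}. Levin's estimates depend on the period, and we need ones that do not. (Uniformly bounded geometry of hyperbolic components is conjectured in \cite{Du}; we prove only what is needed here.) Our distortion bounds rely on the hyperbolic area method that Ye \cite{Ye} introduced to reprove Sullivan's theorem, and on a classical construction of Birkhoff. Orbits are cut at their closest approaches to the critical point in \cite{LPS}. Long iterates are replaced by polynomials, for particular maps, in \cite{Br2,DY1}.

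Throughout, $f=f_c$, and $B(z,r)$ is an open disk. ``Koebe'' refers to the one-quarter and distortion theorems. The hyperbolic metric of curvature $-1$ on an open set $W$ has density $\rho_W$ and distance $d_W$. We put $d_W(x,y)=\infty$ unless $x$ and $y$ lie in the same component of $W$.

\section{Iterates close to the identity.}\label{SecId}

Both theorems rest on a bound for the set where an iterate is close to the identity. In this section $c$ is arbitrary, and constants depend neither on $c$ nor on $n$.

Let $g=f^n$ and $v(z)=g(z)-z$. The set $V$ of finite critical values of $g$ has at most $n$ points. Let $r(z)$ be the radius of the largest disk about $z$ on which $g$ is injective; this function is $1$-Lipschitz and semialgebraic. Put
$$e(z)=\max\{|v'(z)|,\ |v(z)|/r(z)\},\qquad |\Gamma|=\int_\Gamma\frac{|dz|}{|v|}\quad\text{for a curve }\Gamma .$$
Since $g$ is a polynomial, the argument principle gives:
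\begin{itemize}
\item[(F)] a branch of $g^{-1}$ that is single-valued along a Jordan curve extends univalently to the interior of the curve.
\end{itemize}

\begin{Lm}\label{LmTwo}
There are $\eps_0,C_0>0$ with the following property. If $e(z)<\eps_0$ and the component of $z$ in $\{e<\eps_0\}$ is not contained in $B(z,r(z)/2)$, then $B(z,C_0r(z))$ contains two points of $V$ at distance at least $r(z)/C_0$ from each other.
\end{Lm}
\begin{proof}
Take counterexamples with $\eps_0\to0$ and $C_0\to\infty$, rescaled so that $z=0$ and $r(z)=1$. Any limit of $g$ on $\md$ fixes $0$ and has derivative $1$ on a continuum, so $g\to\mathrm{id}$ on $\md$. Along a subsequence, the sets $V$ accumulate at no more than one point $a\in\mc$.

By Koebe, the continuation of $g^{-1}$ along any fixed path avoiding $a$ also tends to the identity. Distinct inverse branches on a disk have disjoint images. So the continuation is eventually single-valued along a circle $|z|=R\ge3$ that misses $a$. By (F), $g$ is then injective on $B(0,2)$, which contradicts $r(0)=1$.
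\end{proof}

\begin{Prop}\label{PropPer}
For each $\eps\le\eps_0$ there is $C_\eps$ such that the following holds. Let $S$ be a union of at most $2n$ connected sets on which $e<\eps/2$. Then $S$ lies in a bounded open set $\cR\subset\{e<\eps\}$ with piecewise smooth boundary, such that
$$|\partial\cR|+\int_{\cR}\frac{dx\,dy}{r^2}\le C_\eps n .$$
\end{Prop}
\begin{proof}
Let $\cR'$ be the union of the components of $\{e<\eps\}$ that meet $S$. Choose a maximal disjoint family of disks $B(z_k,r_k/100)$, where $z_k\in\cR'$ and $r_k=r(z_k)$. The disks $B_k=B(z_k,r_k/10)$ cover $\cR'$.

A component contained in some $B(z_k,r_k/2)$ holds boundedly many centers. For any other center, Lemma~\ref{LmTwo} shows that $B(z_k,r_k/100)$ has definite hyperbolic area in $\mc\setminus V$. The total area of $\mc\setminus V$ is less than $2\pi n$. Hence there are $O(n)$ disks, which bounds the integral of $r^{-2}$.

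On $B_k$, Koebe gives $|v''|\le C/r_k$ and $|\nabla e|\le C/r_k$. Where $e\ge\eps/2$, either $|v|\ge\eps r_k/4$, or $|v'|\ge\eps/2$. In the second case $v$ is univalent, with $|v'|\ge\eps/4$, on a disk of radius comparable to $\eps r_k$. So the integral of $1/|v|$ over $B_k\cap\{e\ge\eps/2\}$ is at most $C'_\eps r_k$. By the coarea formula,
$$\int_{\eps/2}^{\eps}\big|\cR'\cap\{e=t\}\big|\,dt\le C''_\eps n.$$
Take $\cR=\cR'\cap\{e<t\}$ for a suitable $t\in(\eps/2,\eps)$.
\end{proof}

\begin{Cor}\label{CorTan}
Suppose that all cycles of $f$ are repelling, and that $\lambda$ is the multiplier of one of them. If $k\ge1$ and $|\lambda^k-1|<\eps_0/2$, then $|\lambda|-1\le C|\lambda^k-1|^2$.
\end{Cor}
\begin{proof}
Let $q$ be the period. Apply Proposition~\ref{PropPer} with $n=kq$, $\eps=\eps_0$, and $S$ the cycle. The residue theorem gives
$$\sum_{p\in\cR,\ g(p)=p}\frac{|g'(p)|^2-1}{2|g'(p)-1|^2}=\re\frac1{2\pi i}\int_{\partial\cR}\frac{1+v'/2}{v}\,dz=O(kq).$$
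All terms are positive, and $q$ of them are at least $k(|\lambda|-1)/|\lambda^k-1|^2$.
\end{proof}

\section{Proof of Theorem~\ref{ThPar}.}

\subsection{Invariant quadratic differentials.}
We identify a function $A$ with the differential $A\,dz^2$. Write $g^*A=(A\circ g)g'^2$ and $\cT A(z)=\sum_{f(w)=z}A(w)/f'(w)^2$.

\begin{Lm}[Levin \cite{Le}]\label{LmLevin}
Let $\mathbf b=(b_i)$ be a cycle with multiplier $\lambda\ne0,1$. There is a function
$A_{\mathbf b}=\sum_i\big((z-b_i)^{-2}+\beta_i(z-b_i)^{-1}\big)$ such that
$$A_{\mathbf b}-\cT A_{\mathbf b}=\frac{\dot\lambda}{\lambda}\cdot\frac1{z-c},$$
where the dot denotes $d/dc$.
\end{Lm}
\begin{proof}
We have $\cT(z-b)^{-1}=\frac1{2b}\big((z-f(b))^{-1}-(z-c)^{-1}\big)$. Differentiating in $b$ gives $\cT(z-b)^{-2}$. Since $\lambda\ne1$, the cyclic system $\beta_{i+1}=\beta_i/(2b_i)-1/(2b_i^2)$ has a solution, and for this solution $A_{\mathbf b}-\cT A_{\mathbf b}=(\sum\beta_i)/(z-c)$.

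From $\dot b_{i+1}=2b_i\dot b_i+1$ we get $\beta_{i+1}\dot b_{i+1}=\beta_{i+1}+\beta_i\dot b_i-\dot b_i/b_i$. Summing over $i$ yields $\sum\beta_i=\sum\dot b_i/b_i=\dot\lambda/\lambda$.
\end{proof}

Let $\Delta$ be a disk not containing $0$ or $1$. Call $(c,A)$ a {\it $(q,\Delta)$-pair} if $\cT A=A$ and $A=A_{\mathbf b}+tA_{\mathbf b'}$, where $|t|\le1$ and $\mathbf b,\mathbf b'$ are distinct cycles of $f_c$ of period $q$, with multipliers $\lambda,\lambda'\in\Delta$. The second term may be absent. We record some properties of such a pair.

The equation $\cT A=A$ forces $A=O(z^{-3})$ at infinity. Let $g=f^n$, where $q$ divides $n$. For each branch $h$ of $g^{-1}$ put $\Phi_h=h^*A/A$, so that $\sum_h\Phi_h=1$. Remove small disks about the poles, change variables, and let the disks shrink. The result is
\begin{equation}\label{EqLoss}
\int_\mc\Big(\sum_h|\Phi_h|-1\Big)|A|\,dx\,dy=n\ell,\qquad\ell=2\pi\big(\log|\lambda|+|t|\log|\lambda'|\big).
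\end{equation}
The integrand is non-negative.

Let $\Sigma$ consist of $\infty$ and the zeros of $A$. At most $12q$ horizontal trajectories of $A$ issue from $\Sigma$. Near $b_i\in\mathbf b$ use the coordinate $w=\int\sqrt A\,dz=\log(z-b_i)+O(1)$, taken modulo $2\pi i$. Continue its inverse along horizontal lines until they hit $\Sigma$. This gives a holomorphic map $Z_i:Y_i\to\mc$ with $Z_i^*A=dw^2$. Here $Y_i$ is the cylinder $\mc/2\pi i\mathbb Z$ with finitely many slits $w_0+[0,\infty)$ removed. These maps have the following properties (cf.\ \cite{St}).
\begin{itemize}
\item[(Z1)] The $Y_i$ have at most $12q$ slits in total. The $Z_i$ together cover each point at most twice, since a trajectory has two ends.
\item[(Z2)] $Z_i$ is injective on disks and horizontal strips in $Y_i$ of width less than $2\pi$. Indeed, a coincidence $Z_i(w_1)=Z_i(w_2)$ would give $Z_i(w)=Z_i(w_1+w_2-w)$, and hence a critical point at the midpoint.
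\item[(Z3)] Along a full horizontal strip in $Y_i$, the map $Z_i$ tends to a double pole $b'$ as $\re w\to+\infty$. This is because the $|A|$-area away from the poles is finite. There $(Z_i-b')/Z_i'\to s$, for some $s\neq0$ with $\re s\le0$.
\end{itemize}

\subsection{Transversality near the unit circle.}

\begin{Prop}\label{PropNoPair}
Suppose that all cycles of $f_{c_0}$ are repelling. Let $\lambda_j$ be multipliers of cycles of $f_{c_0}$, of periods $q_j$, with $\lambda_j\to\lambda_*$ and $|\lambda_*|=1$. Put $\Delta_j=B(\lambda_j,10(|\lambda_j|-1))$. For large $j$, we have $0,1\notin\Delta_j$, and there is no $(q_j,\Delta_j)$-pair.
\end{Prop}
\begin{proof}
The first claim follows from Corollary~\ref{CorTan}. Suppose that pairs $(c,A)$ exist along a subsequence. We drop the index $j$; the symbols $o(\cdot)$ and $O(\cdot)$ refer to $j\to\infty$. Note that $\ell\to0$.

\medskip\noindent
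{\it Case 1: $\lambda_*$ is not a root of unity.}
Take $n=q$. By (Z1) and \eqref{EqLoss}, we can choose $i$ such that the slits of $Y_i$ and the points of $Z_i^{-1}(V)$ number at most $42$ together, and, with $Z=Z_i$,
\begin{equation}\label{EqLocLoss}
\int_{Y_i}\Big(\sum_h|\Phi_h\circ Z|-1\Big)\le6\ell\to0 .
\end{equation}
There is at least one slit. Otherwise $Z$ would be an entire, locally injective, at most two-to-one function of $e^w$, hence affine, and $A$ would have a double pole at $\infty$.

Let $h$ be the branch fixing $b_i$. Translate $w$ so that $\{\re w<0\}$ is the largest half-cylinder in $Y_i$ on which $h\circ Z$ is holomorphic. Pass to a subsequence along which each slit, and each point of $Z^{-1}(V)$, converges or leaves every compact set. Let $Y$ be the complement of the limit slits, and $F$ the finite set of limit points.

Put $\Phi=\Phi_h\circ Z$. The function $|\Phi|+|1-\Phi|-1$ is subharmonic and is bounded by the integrand in \eqref{EqLocLoss}. It vanishes only where $\Phi\in[0,1]$. Hence any limit of $\Phi$, continued along a path in $Y\setminus F$, is constant. On $\{\re w<0\}$, $\Phi$ is a holomorphic function of $e^w$, equal to $1$ at $e^w=0$. So the constant is $1$.

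Two different branches cannot both have $\Phi_h\to1$ on a disk, by \eqref{EqLocLoss}. Therefore $h\circ Z$ is eventually single-valued on any compact part of $Y\setminus F$. By (Z2) and (F), it extends to any compact part of $Y$, and $\Phi\to1$ there. By our normalization, it follows that the finite set $E$ of endpoints of limit slits on the circle $\re w=0$ is not empty.

On $\{\re w\le-a\}$, for any $a>0$, we can write $h\circ Z=Z\circ H$ with $H'^2=\Phi$. The Schwarz lemma in the variable $e^w$ gives $H(w)=w-\log\lambda_*+o(1)$.

Let $w_0\in E$ and $w_1=w_0+\log\lambda_*$. Suppose that $w_1\notin E$, so that $B(w_1,4a)\Subset Y$ for some $a>0$. On this disk $(h\circ Z)^*A=(1+o(1))dw^2$. So for $w'$ near $w_1-a$, the horizontal trajectory through $h(Z(w'))$ runs for length $2a$ in both directions without meeting $\Sigma$. But we can choose such a $w'$ with $H(w')+a$ the endpoint of a slit of $Y_i$, and then the trajectory meets $\Sigma$ after length $a$.

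Thus $E$ is invariant under translation by $\log\lambda_*$. This is impossible for an irrational rotation.

\medskip\noindent
{\it Case 2: $\lambda_*^k=1$ for some $k\geq1$.}
Take $n=kq$. Let $\mu$ and $\mu'$ be the principal logarithms of $\lambda^k$ and $\lambda'^k$, and put $\theta=|\mu|$. Then $\theta\to0$, and by Corollary~\ref{CorTan},
$$\mu'-\mu,\quad\re\mu,\quad\re\mu',\quad\ell\qquad\text{are all }O(\theta^2).$$
Fix a small absolute constant $\eps$, and let $\cR$ be given by Proposition~\ref{PropPer}, with $S$ the set of poles of $A$. The map $g$ is injective on $\overline\cR$: if $g(x)=g(y)$ and $r(x)\ge r(y)$, then $|x-y|\le2\eps r(x)$, so $x=y$.

Put $\sigma=g'/v^2$. For $y=g(z)$ we have
$$g^*\sigma(z)-\sigma(z)=g'(z)\left(\frac{g'(z)g'(y)}{(g(z)-g(y))^2}-\frac1{(z-y)^2}\right).$$
On $\cR$ this is $O(r(z)^{-2})$, by compactness of the class of univalent functions. Hence $\int_\cR|g^*\sigma-\sigma|=O(n)$.

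Let $\mathcal G$ be the part of $\cR$ where both $|A|$ and $|g^*A|$ are at most $4\theta^2|\sigma|$. We claim that
\begin{equation}\label{EqG}
\int_{\mathcal G}|g^*A-A|=O(\theta^2n).
\end{equation}
Consider the density $\mathfrak m=\min(|A|,4\theta^2|\sigma|)$. Let $\cR^\circ$ be $\cR$ with tiny disks about the poles removed. By a winding number count, $g(\cR^\circ)\setminus\cR^\circ$ is covered by the segments $[z,g(z)]$ with $z\in\partial\cR^\circ$.

The segments starting on $\partial\cR$ sweep out $\mathfrak m$-mass $O(\theta^2|\partial\cR|)$. Those starting on a tiny circle stay in an annulus of modulus $O(\theta^2)$ about the pole, which has mass $O(\theta^2)$. So $\int_{g(\cR^\circ)}\mathfrak m-\int_{\cR^\circ}\mathfrak m\le O(\theta^2n)$. Changing variables and replacing $g^*\sigma$ by $\sigma$, we obtain
$$\int_{\cR^\circ}u_1\le O(\theta^2n),\qquad u_1=\min(|g^*A|,4\theta^2|\sigma|)-\min(|A|,4\theta^2|\sigma|).$$
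Also, by \eqref{EqLoss} and the injectivity of $g$,
$$\int_\cR u_2\le n\ell,\qquad u_2=|A|+|g^*A-A|-|g^*A| .$$
Now $u_1+u_2\ge0$ everywhere, and $u_1+u_2=|g^*A-A|$ on $\mathcal G$. This proves \eqref{EqG}.

Consider the horizontal lines in the cylinders $Y_i$ whose heights differ by more than $1/24$ from the heights of all slits. By (Z1), their transverse measure is at least $(2\pi-1)q$. On such a line write $g\circ Z_i(w)=Z_i(w+D(w))$, where $D\to\mu$ as $\re w\to-\infty$. Follow the line to the right, and stop when $Z_i(w)\in\partial\cR$ or $|D-\mu|=\theta/10$. Up to that moment, (Z2) and Koebe give
\begin{equation}\label{EqD}
v\circ Z_i=(1+o(1))Z_i'D,\qquad 1+D'=(1+o(1))\,g'\circ Z_i .
\end{equation}
Since $A\circ Z_i=(Z_i')^{-2}$ and $g^*A/A=(1+D')^2$, it follows that $|A|\le2\theta^2|\sigma|$ there, that the line stays in $\mathcal G$, and that $|g^*A-A|\ge|D'||A|$.

A line stopped for the second reason has $\int|D'|\ge\theta/10$. By \eqref{EqG} and (Z1), such lines have measure $O(\theta n)$. The lines stopped on $\partial\cR$ have measure $O(\theta|\partial\cR|)=O(\theta n)$, because $|A|^{1/2}=O(\theta/|v|)$ at the stopping points. As $n=kq$ and $\theta\to0$, some line is never stopped.

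This line tends to a pole. Far along it, (Z3) and \eqref{EqD} give $D/\mu=(1+o(1))s$ with $\re s\le0$. This contradicts $|D/\mu-1|<1/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThPar}]
The parameters with an indifferent cycle lie on countably many real-algebraic curves, and those with an attracting cycle are hyperbolic. It remains to show that the set $\mathcal E$ of parameters at which all cycles are repelling and $\inf|\lambda|=1$ has zero area.

Let $c_0\in\mathcal E$. Choose cycles as in Proposition~\ref{PropNoPair}, with distinct periods $q_j$, and take $j$ large. Consider the pairs formed by a parameter and one of its cycles of period $q_j$ with multiplier in $\Delta_j$. Since $1\notin\Delta_j$, they form a Riemann surface with local coordinate $c$, and cycle points cannot collide. Multipliers are large when $|c|$ is large. So the multiplier maps this surface properly to $\Delta_j$.

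If $\dot\lambda=0$ somewhere, Lemma~\ref{LmLevin} yields a $(q_j,\Delta_j)$-pair. Hence the map is a covering, and there is an inverse branch $\lambda\mapsto c(\lambda)$ on $\Delta_j$ with $c(\lambda_j)=c_0$. This branch is univalent. Otherwise one map would have two such cycles, and by Lemma~\ref{LmLevin} a linear combination of their differentials would again yield a pair.

With $s=|\lambda_j|-1$, the set $B(\lambda_j,4s)\cap\md$ contains a disk of radius $s$. By Koebe, its image contains a disk $B_j$ whose radius is at least a fixed fraction of $\dist(c_0,B_j)$. Parameters in $B_j$ have an attracting cycle of period $q_j$. So the $B_j$ avoid $\mathcal E$, are pairwise disjoint, and lie in the Mandelbrot set; in particular their radii tend to $0$. Thus $\mathcal E$ has no Lebesgue density point.
\end{proof}

\section{Proof of Theorem~\ref{ThAlg}.}

From now on $f$ is uniformly repelling with constant $\eta<1$, and other constants may depend on $f$. If $J=J_c$ is disconnected, then $f$ is hyperbolic. So we assume that $J$ is connected, and hence $|c|\le2$. By Sullivan's theorem and the classification of Fatou components, the filled Julia set has empty interior. In particular $0\in J$. We denote by $G$ the Green function of $J$; it is subharmonic, and $G\circ f=2G$.

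\subsection{A closing lemma.}

\begin{Prop}\label{PropClose}
There is $\kappa_0>0$ such that no iterate $g=f^n$, $n\ge1$, satisfies $|g(z)-z|\le\kappa_0r_0$ throughout a disk of radius $r_0$.
\end{Prop}
\begin{proof}
We use the notation of Section~\ref{SecId}. Let $\eps$ be small, $e(x)\le\eps$, and $0\le j\le n$. The map $f^j$ commutes with $g$ and is univalent on $B(x,r(x))$. So Koebe gives
\begin{equation}\label{EqInv}
v(f^j(x))=(1+O(\eps))Df^j(x)v(x),\qquad v'(f^j(x))=O(\eps).
\end{equation}
The components of $\{|v'|<\eta\}$ are simply connected, and they contain no zero of $v$. Thus $dz/v$ has a primitive $w$ on this set.

Let $\Gamma\subset\{e\le\eps\}$ be a path from $x$ to $f^s(x)$, where $0<s<n$. The chain $\sum_{j<n}f^j(\Gamma)-\sum_{j<s}f^j([x,g(x)])$ is a cycle in $\{|v'|<\eta\}$. Integrating $dz/v$ over it and using \eqref{EqInv}, we get
\begin{equation}\label{EqLoop}
\Big|\int_\Gamma\frac{dz}v-\frac sn\Big|\le C\eps(1+|\Gamma|).
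\end{equation}

Fix $\eps\le\eps_0$ so small that all this holds with $C\eps<1/2$, and fix $R>\max(2C_\eps,1)$. Suppose that the statement fails for arbitrarily small $\kappa_0$; below, $o(1)$ refers to $\kappa_0\to0$. Take a counterexample $U=B(z_0,r_0)$ with $n$ minimal, and write $tU=B(z_0,tr_0)$.

On $0.99U$ we have $v'=o(1)$, so $v\ne0$ and $g$ is injective there. Hence $f^j$ is injective on $0.98U$ for all $j\le2n$. By Koebe, $e=o(1)$ on $f^j(0.95U)$ for $0\le j\le n$.

Let $I$ be the segment of length $R|v(z_0)|$, centered at $z_0$ and perpendicular to $v(z_0)$. Put $I_j=f^j(I)$ for $0\le j<n$. By \eqref{EqInv}, $|I_j|<2R$, and $\im w$ is strictly monotone along $I_j$, with variation more than $R/2$. Apply Proposition~\ref{PropPer} to $S=\bigcup I_j$.

The flow $\dot z=v(z)$ preserves $\im w$ and increases $\re w$ at unit speed. Since $w$ is bounded on $\overline\cR$, every trajectory leaves $\cR$. The total variation of $\im w$ along $\partial\cR$ is at most $C_\eps n<nR/2$. Therefore some arc of a trajectory in $\cR$, of duration $\Lambda\ge0$, joins two different curves $I_i$ and $I_{i+s}$, where $0<s<n$.

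Complete this arc, along these two curves, to a path $\Gamma$ from $f^i(z_0)$ to $f^{i+s}(z_0)$. Then $|\Gamma|\le\Lambda+4R$ and $|\int_\Gamma dz/v|\ge\Lambda-4R$. So \eqref{EqLoop} gives $|\Gamma|=O(R)$. The path $f^{n-i}(\Gamma)$ then shows that, for some constant $C'\ge2$,
$$|f^s(y)-y|\le C'|v(y)|\qquad\text{at }y=g(z_0).$$
At any $y\in0.9U$ where this inequality holds, apply \eqref{EqLoop} to the segment $[y,f^s(y)]$, with $o(1)$ in place of $\eps$. We find that $f^s(y)-y=(s/n+o(1))v(y)$. By connectedness, this holds on all of $0.9U$.

If $s\le n/2$, then $|f^s-\mathrm{id}|\le0.6\kappa_0r_0$ on $0.9U$. If $s>n/2$, then $|f^{n-s}-\mathrm{id}|\le0.6\kappa_0r_0$ on $f^s(0.9U)\supset0.8U$. Either way $n$ was not minimal.
\end{proof}

Given an orbit $x_0,\dots,x_s$, we write $\varphi_j$ for the branch of $f^{-(s-j)}$ that sends $x_s$ to $x_j$.

\begin{Cor}\label{CorSep}
There are $\kappa,a>0$ and a function $N(\Lambda)$ with the following properties.
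\begin{itemize}
\item[(i)] If $s\ge1$, $f^s$ is univalent on $B(z,r)$, and $|f^s(z)-z|\le\kappa r$, then $|Df^s(z)|\ge1+\eta/2$.
\item[(ii)] Let $\Omega$ be a bounded open set with simply connected components. If $s\ge1$ and $f^s$ maps the $\Omega$-ball of radius $a$ about $y$ into $\Omega$, then $d_\Omega(y,f^s(y))\ge\kappa$.
\item[(iii)] For any orbit $x_0,\dots,x_s$, there are at most $N(\Lambda)$ indices $j$ such that $\varphi_j$ is defined on $B(x_s,r)$, $|x_j-x_s|\le\Lambda r$, and $|\varphi_j'(x_s)|\ge1/\Lambda$.
\end{itemize}
\end{Cor}
\begin{proof}
Suppose that affine conjugates of iterates of $f$ converge near $0$ to a map $F$ with $F(0)=0$. Then $F\ne\mathrm{id}$, by Proposition~\ref{PropClose}. By Hurwitz's theorem $F'(0)$ is a limit of multipliers, so $|F'(0)|\ge1+\eta$.

A sequence of counterexamples to (i) with $\kappa\to0$ would violate this, by Koebe. So would counterexamples to (ii), by Koebe and the Schwarz lemma, provided that $\coth(a/2)<1+\eta$.

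In (iii) we have $|\varphi_j'(x_s)|\le4(\Lambda+2)$. Otherwise $f^{s-j}$ would map $B(x_s,2r)$ into $B(x_s,r)$ and have an attracting fixed point. For two of the indices, $i<j$, the map $f^{j-i}=\varphi_j\circ\varphi_i^{-1}$ is univalent on $B(x_i,r/4\Lambda)$. By (i), either $|x_i-x_j|>\kappa r/4\Lambda$, or $|\varphi_j'(x_s)|\ge(1+\eta/2)|\varphi_i'(x_s)|$. The pigeonhole principle finishes the proof.
\end{proof}

\subsection{Hyperbolic area.}

Let $W$ be a bounded open set with $f^{-1}(W)\subset W$. Denote by $\mu$ its hyperbolic area, and put $\nu=(\rho_{W\setminus\{c\}}^2-\rho_W^2)\,dx\,dy$. Since $f$ is a covering over $W\setminus\{c\}$, the Schwarz lemma gives
\begin{equation}\label{EqYe}
\mu(S)\le\mu(f(S))+\nu(f(S))\qquad\text{whenever }f\text{ is injective on }S\subset f^{-1}(W).
\end{equation}
Moreover $\nu(W)\le2\pi$, by Gauss--Bonnet and approximation of $W$ by finitely punctured spheres \cite[Lemma 2.3]{Ye}. These two facts are the basis of Ye's method. We also need to know that $\nu$ is concentrated near $c$.

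\begin{Lm}\label{LmTail}
$\nu\{d_W(\cdot,c)\ge T\}\to0$ as $T\to\infty$, uniformly in $W$.
\end{Lm}
\begin{proof}
Only the component of $c$ carries mass. On it, put $d=d_W(\cdot,c)$ and $u=\log(\rho_{W\setminus\{c\}}/\rho_W)$. The Schwarz lemma gives $0\le u\le\log\coth(d/2)$. The hyperbolic Laplacian of $u$ is $e^{2u}-1\ge2u$, which is the density of $\nu$ with respect to $\mu$.

For $T\ge2$, let $\chi$ be a smooth non-decreasing function of $d$, equal to $0$ for $d\le T-1$ and to $1$ for $d\ge T$. Since $\Delta d\le\coth d$ as distributions, we can arrange that $\Delta\chi\le C\mathbf 1_{\{T-1\le d<T\}}$. Pair this with $(u-t)^+$, which vanishes for large $d$, and let $t\downarrow0$. We obtain
$$\nu\{d\ge T\}\le C\int_{\{T-1\le d<T\}}u\,d\mu\le C\nu\{T-1\le d<T\}.$$
So the tails of $\nu$ decay geometrically.
\end{proof}

Let $W'\subset W$ be open and $z\in W'$. If some point of $W\setminus W'$ lies within $W$-distance $T$ of $z$, then
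\begin{equation}\label{EqGain}
\rho_{W'}(z)\ge(1+\beta(T))\rho_W(z),\qquad\text{where }\beta(T)>0 .
\end{equation}
To see this, lift to the universal cover of $W$ and compare with a punctured disk.

Let $W(p,r)$ be the set of points whose orbits enter $B(p,r)$ at some time $j\ge0$. Let $X(p,r)$ be the component of $\infty$ in $\hat\mc\setminus W(p,r)$, and put $\Omega(p,r)=\hat\mc\setminus X(p,r)$. The continuum $X(p,r)$ is forward invariant. The open sets $W(p,r)\subset\Omega(p,r)$ are bounded and backward invariant, and the components of $\Omega(p,r)$ are simply connected. The next lemma is a version of Birkhoff's argument.

\begin{Lm}\label{LmBirk}
$X(p,r)$ meets $\partial B(p,r)$. Consequently, by Koebe,
\begin{equation}\label{EqBirk}
\rho_{W(p,r)}(z)\ge\rho_{\Omega(p,r)}(z)\ge\frac1{2(|z-p|+r)} .
\end{equation}
\end{Lm}
\begin{proof}
Write $B=B(p,r)$ and $W=W(p,r)$. If the claim fails, some Jordan curve $\Gamma\subset W\setminus\overline B$ surrounds $B$. Let $U$ be the component of $W\setminus\overline B$ that contains $\Gamma$, and put $M=\sup_UG$. Then $0<M<\infty$.

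Let $\tau\ge1$ be the first time at which $f^\tau(U)$ meets $B$. Then $f^\tau(U)$ is a connected open subset of $W$. So each of its points lies in $U$ or inside $\Gamma$. By the maximum principle $G\le M$ on $f^\tau(U)$. Thus $2^\tau M\le M$, which is absurd.
\end{proof}

\subsection{Distortion bounds.}

\begin{Lm}\label{LmPull}
There are $T,\eps>0$ with the following property. Let $B$ be a disk, and let $W_0$ be the set of points whose orbits enter $B$. Let $x_0,\dots,x_s$ be an orbit with $x_s\in B$ and $d_{W_0}(x_j,c)\ge T$ for $1\le j\le s$. Then all the branches $\varphi_j$ are defined on $B(x_s,\eps\dist(x_s,\partial B))$, and their images have $W_0$-diameter at most $10$.
\end{Lm}
\begin{proof}
We use induction on $s$. Put $r=\eps\dist(x_s,\partial B)$ and $W=W(x_s,8r)$. By \eqref{EqBirk}, the $W$-ball of radius $20$ about $x_s$ lies in $B(x_s,\Lambda r)$, for an absolute constant $\Lambda\ge8$. We take $\eps=1/(2\Lambda)$, so that $W\subset W_0$. Call $j$ a {\it visit} if $x_j\in B(x_s,\Lambda r)$. We take $T>10$ so large that the tail at $T-10$ in Lemma~\ref{LmTail} is less than $1/N(\Lambda)$.

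Define radii $t_s=4r\ge t_{s-1}\ge\dots$ and sets $E_j=\varphi_j(B(x_s,t_j))$ of $W$-diameter at most $10$ as follows. If $j\ge1$, then $c\notin E_j$, so $\varphi_{j-1}$ is defined on $B(x_s,t_j)$. Let $t_{j-1}\le t_j$ be the largest radius for which its image has diameter at most $10$.

Let $A_j$ be the annulus $\{t_{j-1}<|z-x_s|<t_j\}$. The $\varphi_{j-1}$-image of each concentric circle in $A_j$ has $W$-length at least $10$, since it bounds a disk in $W$ of larger diameter. By the length-area inequality and \eqref{EqYe},
$$\frac{100}{2\pi}\log\frac{t_j}{t_{j-1}}\le\mu(\varphi_{j-1}(A_j))\le\mu(A_j)+\sum_{i=j}^s\nu(\varphi_i(A_j)).$$
The annuli are disjoint and $\mu(E_s)\le4\pi/3$. Summing over $j$ from $k$ to $s$, we get
\begin{equation}\label{EqNib}
\frac{100}{2\pi}\log\frac{4r}{t_{k-1}}\le\frac{4\pi}3+\sum_{i=k}^s\nu(E_i).
\end{equation}

Suppose that $t_k\ge2r$, and that every visit $j\in[k,s]$ has $|\varphi_j'(x_s)|\ge1/\Lambda$. By Corollary~\ref{CorSep}(iii), there are at most $N(\Lambda)$ such visits. If $E_i$ meets $E_{i'}$, where $i\le i'$, then $E_{s-(i'-i)}$ meets $E_s$, so $s-(i'-i)$ is a visit. Hence no point lies in more than $N(\Lambda)$ of the sets $E_k,\dots,E_s$. The sum in \eqref{EqNib} is then at most $1$, and so $t_{k-1}\ge2r$.

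Proceeding in this way, we either reach $t_0\ge2r$ and are done, or we find a visit $j<s$ with $t_j\ge2r$ and $|\varphi_j'(x_s)|<1/\Lambda$. In the second case Koebe gives
$$\varphi_j(B(x_s,r))\subset B(x_j,r/2)\subset B(x_j,\eps\dist(x_j,\partial B)).$$
The induction hypothesis, applied to $x_0,\dots,x_j$, supplies the remaining branches.
\end{proof}

\begin{Lm}\label{LmShield}
There is $\eps'\in(0,1)$ such that, whenever $c\in W=W(p,r)$, some point within $W$-distance $T+10$ of $c$ lies outside $W(p,\eps'r)$.
\end{Lm}
\begin{proof}
Put $r_1=\eps r/8$ and $x_j=f^j(c)$. We will have $\eps'r<r_1/2$. If no $x_j$ lies in $B(p,r_1)$, then $c$ itself is the required point.

Otherwise let $x_s$ be the first point of the orbit in $B(p,r_1)$, and let $i\le s$ be the last index with $d_W(x_i,c)<T$. By Lemma~\ref{LmPull}, the branches $\varphi_j$ with $i\le j\le s$ are defined on $B(x_s,7r_1)$, and their images have $W$-diameter at most $10$. For each $t\in[r_1,2r_1]$, Lemma~\ref{LmBirk} provides a point $b_t\in X(p,r_1)$ with $|b_t-p|=t$.

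Call $j\in[i,s)$ {\it bad} if $\varphi_j(B(x_s,3r_1))$ meets $B(p,r_1/2)$. Since $|x_j-p|\ge r_1$, Koebe bounds $|\varphi_j'(x_s)|$ from below for bad $j$. The diameter bound and \eqref{EqBirk} give $|x_j-p|=O(r)$. So the number of bad $j$ is bounded, by Corollary~\ref{CorSep}(iii).

For each bad $j$, the set of $t$ with $\varphi_j(b_t)\in B(p,\eps'r)$ has diameter $O(\eps'r)$, again by Koebe. If $\eps'$ is small, some $t$ avoids all these sets. The orbit of $\varphi_i(b_t)$ then never enters $B(p,\eps'r)$.
\end{proof}

\begin{Prop}\label{PropK}
There is $\eps_1\in(0,1)$ such that the following holds. If $|x_j|\ge\delta$ for $0\le j<s$ and $|x_s|\le2\delta$, then all the branches $\varphi_j$ are defined on $B(x_s,\eps_1\delta)$. In particular $|Df^s(x_0)|\ge\eps_1\delta/(4|x_0|)$ when $s\ge1$.
\end{Prop}
\begin{proof}
Put $W_k=W(x_s,\eps'^k\delta)$. By Lemma~\ref{LmPull}, it suffices to find $k$, independent of the orbit and of $\delta$, such that $d_{W_k}(x_j,c)\ge T$ for $1\le j\le s$. We may assume that $c\in W_k$.

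The continuum $X(0,3\delta)$ avoids $W_0$. Being forward invariant, it contains a point at distance $9\delta^2$ from $c$. So $\rho_{W_0}(c)\ge1/(18\delta^2)$. By Lemma~\ref{LmShield} and \eqref{EqGain},
$$\rho_{W_k}(c)\ge(1+\beta(T+10))^k/(18\delta^2).$$
Hence $W_k$ omits a point at distance $o(\delta^2)$ from $c$ as $k\to\infty$, as well as a point at distance $9\delta^2$. Compare $W_k$ with the plane punctured at these two points. For large $k$, the $W_k$-ball of radius $T$ about $c$ lies in $B(c,\delta^2)$. But $|x_j-c|=|x_{j-1}|^2\ge\delta^2$.

The last claim follows from Koebe, because the image of $\varphi_0$ omits $0$.
\end{proof}

Next we show that an orbit must gain expansion in order to approach the critical point. The argument is a quantitative form of Ye's proof that there are no wandering domains.

\begin{Lm}\label{LmPL}
Let $\Omega=\Omega(0,r)$, and let $y_0,\dots,y_s\in\Omega$ be an orbit with $d_\Omega(y_j,c)\ge T'$ for $1\le j\le s$. Then the norm of $Df^s(y_0)$ in the metric of $\Omega$ is at least $1-o(1)$ as $T'\to\infty$, uniformly in $r$ and in the orbit.
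\end{Lm}
\begin{proof}
The map $w\mapsto w^2$ of $\md$ has hyperbolic derivative $(1-e^{-2d})^{1/2}$, where $d=d_\md(w^2,0)$. The sets $f^{-k}(\Omega)$ lie in $\Omega$ and have simply connected components. Hence, for $i<j$,
$$\|Df^{j-i}(y_i)\|\ge\frac{\rho_{f^{i-j}(\Omega)}(y_i)}{\rho_\Omega(y_i)}\prod_{l=i+1}^j\big(1-e^{-2d_\Omega(y_l,c)}\big)^{1/2}.$$
For a $\kappa$-separated set of points at distance at least $T'$ from $c$, the sum of $e^{-2d_\Omega(\cdot,c)}$ is $O(e^{-T'})$.

Call a pair $i<j$ {\it cut} if the ball of radius $a$ about $y_i$ is not contained in $f^{i-j}(\Omega)$. If no pair is cut, then the orbit is $\kappa$-separated by Corollary~\ref{CorSep}(ii), and we are done. Otherwise take a cut pair with $j$ minimal. The points $y_0,\dots,y_{j-1}$ are $\kappa$-separated, so \eqref{EqGain} gives
$$\|Df^j(y_0)\|\ge(1+\beta(a))(1-O(e^{-T'}))\ge1$$
for large $T'$. Now repeat the argument for $y_j,\dots,y_s$.
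\end{proof}

\begin{Lm}\label{LmDeep}
There are $Q>1$ and $\beta_0>0$ with the following property. Let $\Omega=\Omega(0,r)$ and $\Omega'=\Omega(0,r/Q^2)$. If $y_0,\dots,y_s\in\Omega'$ is an orbit and $y_s$ is its first point in $B(0,r/Q)$, then
$$\rho_{\Omega'}(y_s)|Df^s(y_0)|\ge(1+\beta_0)\rho_\Omega(y_0).$$
\end{Lm}
\begin{proof}
Take counterexamples with $Q\to\infty$ and $\beta_0\to0$. The continuum $X(0,r/Q^2)$ contains a point at distance $r^2/Q^4$ from $c$, while $|y_j-c|\ge r^2/Q^2$ for $j\ge1$. By Koebe, $d_{\Omega'}(y_j,c)\ge\log Q$ for $j\ge1$.

Let $\psi_s$ be a Riemann map from $\md$ onto a component of $\Omega'$, with $\psi_s(0)=y_s$. Let $\psi_j$ be its pullback along the orbit. By downward induction on $j$ and Lemma~\ref{LmPL}, each $\psi_j$ is defined on the hyperbolic ball of radius $\frac14\log Q$ about $0$, and has derivative at most $1+o(1)$ there as a map into $\Omega'$.

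By assumption, the derivative of $\psi_0$ at $0$ is at least $1-o(1)$ as a map into $\Omega$, and hence also as a map into $\Omega'$. By Lemma~\ref{LmPL}, the latter bound holds for every $\psi_j$. The Schwarz lemma now shows that on compact sets all the $\psi_j$ are asymptotically isometric as maps into $\Omega'$, and that $\psi_0$ is asymptotically isometric as a map into $\Omega$.

Fix a large $R$. Let $\mathbb B\subset\md$ be the hyperbolic ball of radius $R$ about $0$, and put $E_j=\psi_j(\mathbb B)$. Let $\mu$ and $\nu$ be the measures associated with $\Omega$. Then $\mu(E_0)\to2\pi(\cosh R-1)$. On the other hand $\mu(E_s)\to0$, because $E_s\subset B(0,C_Rr/Q)$ by \eqref{EqBirk}. By \eqref{EqYe} and the bound $\nu(\Omega)\le2\pi$, some point lies in $M$ of the sets $E_j$, where $M$ is a fixed integer with $M\ge\cosh R-3$. Iterating that point forward, we find $M$ distinct integers $k\ge0$, one of them $0$, such that $E_{s-k}$ meets $E_s$.

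Along a subsequence, the corresponding maps $\psi_s^{-1}\circ\psi_{s-k}$ converge to $M$ isometries of $\md$, each moving $0$ by at most $2R$. Their inverses are the limits of $\psi_s^{-1}\circ f^k\circ\psi_s$, so they commute. The quotient of any two of them, taken in a suitable order, is the limit of $\psi_s^{-1}\circ f^{k'-k}\circ\psi_s$ with $k'>k$. By Corollary~\ref{CorSep}(ii), this quotient moves every point by at least $\kappa$.

So the isometries are translations along a common axis, and their signed lengths form a $\kappa$-separated subset of $[-2R,2R]$. This gives $\cosh R-3\le4R/\kappa+1$, which is false for large $R$.
\end{proof}

\begin{Prop}\label{PropDepth}
There are $\alpha,C>0$ such that, if $0<\delta\le|z_0|$ and $z_t$ is the first point of the orbit of $z_0$ in $B(0,\delta)$, then
$$|Df^t(z_0)|\ge C^{-1}(\delta/|z_0|)^{1-\alpha}.$$
\end{Prop}
\begin{proof}
Put $r_k=2|z_0|Q^{-k}$. If $r_1<2\delta$, the claim follows from Proposition~\ref{PropK}. Otherwise consider the even $k\ge0$ with $r_{k+1}\ge2\delta$. Let $t_k\le t$ be the time of first entry into $B(0,r_k)$, and put
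$$S_k=\rho_{\Omega(0,r_{k+1})}(z_{t_k})\,|Df^{t_k}(z_0)| .$$
By \eqref{EqBirk}, $S_0\ge1/(6|z_0|)$. By Lemma~\ref{LmDeep}, $S_k\ge(1+\beta_0)S_{k-2}$. By Proposition~\ref{PropK}, the disk $B(z_t,\eps_1\delta)\subset B(0,r_{k+1})$ pulls back univalently to time $t_k$, and its pullback lies in $\Omega(0,r_{k+1})$. So the Schwarz lemma gives $S_k\le2|Df^t(z_0)|/(\eps_1\delta)$. Take $k$ as large as possible.
\end{proof}

We now put these bounds in the form used by the algorithm. Write $z_j=f^j(z)$ and
$$\omega(z)=\min(|z|,1),\qquad L_t(z)=|Df^t(z)|\frac{\omega(z)}{\omega(z_t)},\qquad R_t(z)=\frac{\omega(z)}{\max_{j\le t}L_j(z)} .$$
If the orbit has hit $0$ by time $t$, we put $R_t(z)=0$. Note that $L_{s+t}(z)=L_s(z)L_t(z_s)$.

\begin{Prop}\label{PropSum}
There is an integer $C_1$ such that, if $|z|\le5$, $m\ge1$ and $R_t(z)\ge2^{-m}$, then the following hold for all $j\le t$.
\begin{itemize}
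\item[(a)] $|z_j|\ge C_1^{-1}|z|\,(R_t(z)/|z|)^{C_1}$.
\item[(b)] $|Df^j(z)|\ge2^{-C_1m^2}$, $|z_j|\le2^{C_1m^2}$, and $t<2^{C_1m^2}$.
\item[(c)] If $0<u\le1$ and $|z'-z|\le uR_t(z)/(C_1m^2)$, then
$$|Df^j(z')/Df^j(z)-1|\le u\qquad\text{and}\qquad|f^j(z')-z_j|\le u\,\omega(z_j).$$
\end{itemize}
\end{Prop}
\begin{proof}
If the orbit first enters $B(0,\delta)$, where $\delta\le|z|$, at a time $j\le t$, then Proposition~\ref{PropDepth} gives $R_t(z)\le\delta/|Df^j(z)|\le C|z|(\delta/|z|)^\alpha$. This proves (a). In particular $|z_j|\ge2^{-O(m)}$.

For the other estimates on $f^j$ we may take $j=t$. Let $t'\le t$ be the last time with $|z_{t'}|\le5$. Cut $[0,t']$ as follows. Starting from $i=0$, let $i'$ be the last time in $[i,t']$ at which $|z_{i'}|\le2\min_{[i,t']}|z_l|$. Make $[i,i']$ one piece. If $i'<t'$, make the single step $[i',i'+1]$ another piece, and restart from $i'+1$. The minimum doubles at each restart, so there are $O(m)$ pieces.

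Apply Proposition~\ref{PropK} to $[i,i']$ with $\delta=|z_{i'}|/2$. It shows that each piece has derivative at least $2^{-O(m)}$. Together with Koebe, it also shows that a piece starting at time $i$ is univalent on a disk about $z_i$ of radius at least $C^{-1}R_t(z)|Df^i(z)|$. Both statements are clear for single steps.

Thus $|Df^{t'}(z)|\ge2^{-O(m^2)}$. After time $t'$, each step multiplies the derivative by at least $3$. From time $t'+1$ on, the derivative also grows at least as fast as $|z_l|$. Since $|Df^t(z)|\le2^m$, there are $O(m^2)$ such steps, and $|z_t|\le2^{O(m^2)}$. Treating each of these steps as a piece, we have written $f^t$ as a composition of $O(m^2)$ pieces. Applying Koebe to them in turn gives (c).

Finally, for $i<j\le t$, parts (b) and (c) as proved so far show that $f^{j-i}$ is univalent on a disk of radius $2^{-O(m^2)}$ about $z_i$. If $t$ exceeded $2^{Cm^2}$ for a large $C$, the pigeonhole principle would give $i<j$ violating Corollary~\ref{CorSep}(i).
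\end{proof}

\subsection{The algorithm}

The machine is given an integer that can serve as $C_1$ and that bounds the absolute constants below. Let $n$ be the precision parameter; ``polynomial'' always means polynomial in $n$. We first build a table of polynomials that approximate long iterates of $f$. Then we use it to follow the orbit of the given point.

\medskip\noindent
{\it Parameters.}
Put $I=C_1(n+20)^2+1$ and $\gamma=1/I$. For $0\le i\le I$, let
$$\mathcal A_i=\{2^{-m_i}\le|z|\le5\},\qquad m_i=20C_1(n+20+I-i).$$
Put
$$m=m_0+20,\qquad\eps=\frac{\gamma}{10^6C_1m^2},\qquad\eps_i=\eps(1-10\gamma)^i .$$
Choose a finite set $\mathcal N_i\subset\mathcal A_i$ of dyadic points such that every $x\in\mathcal A_i$ is within $\gamma\eps_I\omega(x)/2$ of $\mathcal N_i$. These sets can be taken of polynomial size. Write $D_i(\zeta)$ for the closed disk of radius $\eps_i\omega(\zeta)$ about $\zeta$.

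\medskip\noindent
{\it The table.}
For each level $i$ and each $\zeta\in\mathcal N_i$ we store an integer $t=t_i(\zeta)\ge1$ and a polynomial $p_{i,\zeta}$ such that:
\begin{itemize}
\item[(T1)] $L_j(\zeta)\le(1+10\gamma)^i$ for $0\le j<t$;
\item[(T2)] $t\ge2^i$, or $L_t(\zeta)\ge1+3\gamma$;
\item[(T3)] $|p_{i,\zeta}-f^t|\le e_i$ on $D_i(\zeta)$, where the errors $e_i$ are estimated below.
\end{itemize}
At level $0$ take $t=1$, and approximate $f$ using the oracle.

By (T1), $R_{t-1}(\zeta)\ge e^{-10}\omega(\zeta)\ge2^{-m}$. So Proposition~\ref{PropSum}(c) applies with $u=\gamma/10$, up to time $t-1$, on the disk of radius $2\eps\omega(\zeta)$ about $\zeta$. Consequently $Df^t=2f^{t-1}Df^{t-1}$ differs from $Df^t(\zeta)$ by relative error at most $\gamma/4$ on this disk, and $f^t$ is bounded there by $2^{O(m^2)}$. For $x\in D_i(\zeta)$ we also have $\omega(f^t(x))\le\omega(f^t(\zeta))+2\eps\omega(\zeta)|Df^t(\zeta)|$. It follows that
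\begin{equation}\label{EqJump}
L_j(x)\le(1+\gamma)(1+10\gamma)^i\ \text{ for }j<t,\qquad\text{and}\qquad t\ge2^i\ \text{ or }\ L_t(x)\ge1+\gamma .
\end{equation}

A {\it jump of level $i$} from a point $x$ is the following operation. If the computed value of $|x|$ exceeds $4.5$, apply $f$ once. Otherwise pick $\xi\in\mathcal N_i$ within $\gamma\eps_I\omega(x)$ of $x$, and apply $f^{t_i(\xi)}$ by evaluating $p_{i,\xi}$. Its derivative is obtained from $p'_{i,\xi}$. In both cases \eqref{EqJump} holds, with $t$ the length of the jump.

\medskip\noindent
{\it Building level $i+1$.}
For $\zeta\in\mathcal N_{i+1}$, run the following subprogram, starting from $s=0$.
\begin{itemize}
\item[(1)] Make a jump of level $i$ from $f^s(\zeta)$, and add its length to $s$.
\item[(2)] If $s\ge2^{i+1}$, stop.
\item[(3)] Compare $L_s(\zeta)$ with $1+4\gamma$, with tolerance $\gamma$. If it is larger, stop. Otherwise return to (1).
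\end{itemize}
The final value of $s$ is $t_{i+1}(\zeta)$. Property (T2) is clear. Every jump starts at a time $s$ with $L_s(\zeta)\le1+5\gamma$. So \eqref{EqJump} gives (T1), because $(1+5\gamma)(1+\gamma)\le1+10\gamma$. By Proposition~\ref{PropSum}(a), every starting point of a jump has modulus at least $2^{-m_i}$, so the required entries of level $i$ exist.

At most two jumps have length $2^i$ or more. Each of the others multiplies $L_s(\zeta)$ by at least $1+\gamma$. At the start of a jump, $2^{-O(m^2)}\le L_s(\zeta)\le2$, by Proposition~\ref{PropSum}(b). Hence there are $O(Im^2)$ jumps.

The same sequence of jumps serves for the whole disk $D_{i+1}(\zeta)$. Indeed, suppose that a jump starts at $x=f^s(\zeta)$ and uses the entry of $\xi$. By Proposition~\ref{PropSum}(c), the set $f^s(D_{i+1}(\zeta))$ lies within
$$(1+\gamma/10)(1+5\gamma)\,\eps_{i+1}\,\omega(x)\le(1-4\gamma)\,\eps_i\,\omega(x)$$
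of $x$. So it lies in $D_i(\xi)$, at distance at least $\gamma\eps_i\omega(\xi)$ from the boundary. We evaluate this sequence of jumps at $d$ equally spaced points of $\partial D_{i+1}(\zeta)$, and let $p_{i+1,\zeta}$ be the interpolating polynomial, of degree less than $d$.

\medskip\noindent
{\it Precision.}
We work with $2d$ binary digits after the point, and choose $d$ last. Each jump has derivative at most $2^{O(m^2)}$. So the sampled values are accurate to within $2^{O(Im^4)}(e_i+2^{-d})$.

Interpolation at the $d$ points multiplies this error by at most $d$. It also adds an error $2^{O(m^2)-d}$, because the iterate is bounded by $2^{O(m^2)}$ on the disk of twice the radius. Therefore
$$e_{i+1}\le d\,2^{O(Im^4)}(e_i+2^{-d}).$$
The derivatives along the central orbit are approximated with an error of the same form, by Cauchy's estimate.

There are only $I$ levels. Hence a suitable polynomial $d$ makes all errors smaller than the tolerances and margins above, which are of size $2^{-O(m^2)}$ or more. In step (3) we compute $1/L_s$, so that we never divide by a point of the orbit that is too close to $0$. The whole table is built in polynomial time.

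\medskip\noindent
{\it Estimating the distance.}
Points with $|z|>4$ are far from $J$, so let $|z|\le4$. Starting from $s=0$, make jumps of level $I$ along the orbit of $z$. Before each jump, stop if
\begin{itemize}
\item[(A)] the computed value of $|z_s|$ exceeds $4.5$; or else if
\item[(B)] the computed value of $\omega(z_s)/|Df^s(z)|$ is less than $2^{-n}$.
\end{itemize}
By \eqref{EqJump}, $R_j(z)\ge2^{-n-20}$ at all times $j$ before the end of the last jump. By Proposition~\ref{PropSum}(a), every jump starts in $\mathcal A_I$. By Proposition~\ref{PropSum}(b), no jump has length $2^I$ or more. So each jump multiplies $L_s(z)$ by at least $1+\gamma$, and we stop after $O(nI)$ jumps. The errors are controlled as before.

To interpret the result we use the standard distance estimator \cite[Appendix A]{Mi}. Put $H=G/|\nabla G|$ outside $J$, and $H=0$ on $J$. Then $H\circ f=|f'|H$. Up to absolute factors, $H(z)$ equals $\dist(z,J)$ for $|z|\le5$, and $|z|\log|z|$ for $|z|\ge4$.

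In case (A), therefore, the number $|z_s|\log|z_s|/|Df^s(z)|$ equals $\dist(z,J)$ up to an absolute factor. In case (B), since $0\in J$,
$$\dist(z,J)\le C\,\frac{\dist(z_s,J)}{|Df^s(z)|}\le C\,\frac{|z_s|}{|Df^s(z)|}\le C'2^{-n}.$$
Thus in polynomial time we can distinguish $\dist(z,J)\le2^{-n}$ from $\dist(z,J)\ge C''2^{-n}$, where $C''$ is an absolute constant.

To meet Definition~\ref{DefPoly}, replace $n$ by $n'=n+k$, where $2^k>8C''$ is fixed. Apply the test at each point of a $2^{-n'}$-net in the closed disk of radius $2^{-n-2}$ about the given point. Return $1$ exactly when some test reports that its point is close to $J$. The net has bounded size, so Theorem~\ref{ThAlg} is proved. \qed

\end{document}
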